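# Long-time validity of the vortex-wave system at large Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar Navier–Stokes equations with viscosity $\nu$ and initial vorticity made of finitely many point vortices and an arbitrary background in $L^1\cap L^\infty$. The background may be large and discontinuous, and the vortices may lie inside its support. We prove that every vortex stays close to a Lamb–Oseen vortex, and that the vortex-wave system holds up to a small residual, until the time $\nu^{-1/9}|\log\nu|^{-4}$, as long as the vortices stay apart from one another. For one vortex in a background of the same sign we reach the diffusive time $1/\nu$. The vortex remains concentrated at the scale $\sqrt{\nu t}$, it is close to the Lamb–Oseen profile outside a set of times of bounded logarithmic measure, and the vortex-wave system describes the flow on every time window with $t=o(1/\nu)$. This last range is optimal.

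## 1. Introduction

An intense vortex in a planar flow usually outlives the weaker vorticity around it. It winds that vorticity into spirals and drifts through it, while its own core stays nearly circular for a great many turnover times; see for instance [22]. The natural model replaces each core by a point and keeps the ambient vorticity as a field. Two mechanisms limit the time for which this model describes a slightly viscous fluid. Diffusion destroys a point vortex in a time of order $1/\nu$. The ambient strain could act much sooner, by stretching the core at an exponential rate.

The model is the vortex-wave system of Marchioro and Pulvirenti [16]. For vortices with circulations $\gamma_i\ne0$ and positions $Z_i(t)$, and a background vorticity $w$, it reads

$$
\begin{aligned}
&\partial_tw+\Big(K\star w+\sum_j\gamma_jK(\cdot-Z_j)\Big)\cdot\nabla w=0,\\
&\dot Z_i=(K\star w)(Z_i)+\sum_{j\ne i}\gamma_jK(Z_i-Z_j),
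\end{aligned}\tag{1.1}
$$

where $K(x)=x^\perp/(2\pi|x|^2)$ and $x^\perp=(-x_2,x_1)$. We compare it with the Navier–Stokes equations

$$
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K\star\omega, \tag{1.2}
$$

for the initial vorticity

$$
\omega_0=\sum_{i=1}^N\gamma_i\delta_{z_i}+w_0,\qquad w_0\in L^1\cap L^\infty(\mathbb R^2), \tag{1.3}
$$

with distinct points $z_i$. This problem has a unique global solution [10].

Nguyen [21] recently justified (1.1) on each fixed interval $[0,T]$, for one vortex and a smooth, compactly supported background that vanishes near it. The constants there depend on $T$. The proof also relies on a lower bound for the distance between the vortex and the background which is doubly exponentially small in $T$. In this paper the time grows like a power of the Reynolds number, and the background is neither smooth nor separated from the vortices.

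### 1.1 Related results

The system (1.1) was derived from the Euler equations in [1, 17], and from the Navier–Stokes equations for short times in [20]. Uniqueness for (1.1) is studied in [15, 19] and is not used here.

Without a background, Gallay [12] obtained the Lamb–Oseen approximation on fixed time intervals, and Ceci and Seis [3] proved concentration for logarithmic times. Donati and Gallay [9] treated a vortex in a prescribed smooth flow, again on fixed intervals. Much longer times have been reached for special configurations: the dipole [6], general pairs [24], polygonal crystals [5] and self-similar triangles [7]. We are not aware of an earlier result that reaches a power of the Reynolds number in the presence of a general background of order one.

The work closest to ours in method is that of Meyer [18] on the Euler equations without a background. He confines nearly radial vortices of size $\varepsilon$ for times up to $\varepsilon^{-1}|\log\varepsilon|^{-1/2}$, as long as they stay apart. We take from him the idea of coupling an energy deficit with an averaged moment estimate, and also the proof of (2.6) below. His averaging uses that the external field varies slowly, which fails when a background is present. The use of high moments goes back to Iftimie, Sideris and Gamblin [14]. Concentration by conservation of energy goes back to Turkington [23]; see [2, 13] for recent global results for the Euler equations.

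### 1.2 Main results

As in [12, 20], we write $\omega=\sum_i\gamma_i\rho_i+w$, where $\rho_i$ and $w$ solve

$$
\partial_tg+u\cdot\nabla g=\nu\Delta g \tag{1.4}
$$

with initial data $\delta_{z_i}$ and $w_0$. Each $\rho_i(t)$ is a probability density. We set

$$
Z_i(t)=\int x\rho_i\,dx,\qquad I_i(t)=\int|x-Z_i|^2\rho_i\,dx,\qquad \Gamma_{s,a}(x)=\frac{e^{-|x-a|^2/4s}}{4\pi s},
$$

and

$$
L=\log(1/\nu),\qquad T_\nu=\nu^{-1/9}L^{-4}. \tag{1.5}
$$

Fix $d\in(0,1]$ with $|z_i-z_j|\ge2d$ for $i\ne j$. Let $T_\nu^d$ be the largest $T\le T_\nu$ such that $|Z_i-Z_j|\ge d$ on $[0,T]$ for all $i\ne j$. For a single vortex, $T^d_\nu=T_\nu$.

**Theorem 1.1.** *There are $\nu_0,C>0$, depending only on $N$, the $\gamma_i$, $d$ and $\|w_0\|_{L^1}+\|w_0\|_{L^\infty}$, such that for $0<\nu\le\nu_0$, $0<t\le T^d_\nu$ and every $i$,*

$$
I_i(t)\le(4+C/L)\,\nu t, \tag{1.6}
$$

$$
\|\rho_i(t)-\Gamma_{\nu t,Z_i(t)}\|_{L^1}\le CL^2\big(\nu(1+t)^3\big)^{1/4}. \tag{1.7}
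$$

*Moreover, $(Z,w)$ satisfies (1.1) approximately, in the sense that*

$$
\begin{aligned}
\Big|\dot Z_i-(K\star w)(Z_i)-\sum_{j\ne i}\gamma_jK(Z_i-Z_j)\Big|&\le C\sqrt{\nu t}\,|\log\nu t|,\\
\Big\|u-K\star w-\sum_j\gamma_jK(\cdot-Z_j)\Big\|_{L^1}&\le C\sqrt{\nu t}.
\end{aligned}\tag{1.8}
$$

*If all $\gamma_i>0$, $w_0\ge0$ and $\int|x|^2w_0<\infty$, then there is $d>0$ such that $T_\nu^d=T_\nu$ for all small $\nu$.*

The right-hand side of (1.7) is $O(\nu^{1/6})$ on the whole interval. The next theorem covers all times up to $1/\nu$, with no smallness assumption on the background.

**Theorem 1.2.** *Let $N=1$, $\gamma_1>0$, $w_0\ge0$ and $\int|x|^2w_0<\infty$. There are $\nu_0,C>0$, depending only on $\omega_0$, with the following properties for $0<\nu\le\nu_0$. For every $0<t\le1/\nu$ there is a point $a(t)$ such that*

$$
\int_{|x-a(t)|>\lambda\sqrt{\nu t}}\rho_1(x,t)\,dx\le\frac C{\log\lambda}\qquad\text{for all }\lambda\ge2. \tag{1.9}
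$$

*In addition,*

$$
\int_0^{1/\nu}\inf_a\|\rho_1(t)-\Gamma_{\nu t,a}\|_{L^1}^3\,\frac{dt}t\le C. \tag{1.10}
$$

In particular, the exponents $\sigma\in(0,1)$ for which the profile error at time $\nu^{-\sigma}$ exceeds $\delta$ form a set of measure at most $C/(\delta^3L)$.

On such long intervals one cannot expect to follow a single solution of (1.1), because unstable trajectories amplify errors exponentially; compare [8]. The system nevertheless governs the flow on every time window.

**Corollary 1.3.** *Let $N=1$, $\nu_n\to0$ and $t_n\ge0$. Assume either that $t_n\le\frac12T_{\nu_n}$, or that $\omega_0$ is as in Theorem 1.2 and $\nu_nt_n\to0$. Then there are points $a_n$ such that, along a subsequence,*

$$
\omega^{\nu_n}(a_n+\cdot\,,t_n+t)\rightharpoonup\gamma_1\delta_{z(t)}+\bar w(t)\qquad\text{for every }t\ge0,
$$

*where $\bar w\in L^\infty(0,\infty;L^1\cap L^\infty)$ and $(z,\bar w)$ solves (1.1) in the sense of distributions.*

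The condition $\nu_nt_n\to0$ is necessary. By (2.2) below, the vorticity is uniformly bounded once $\nu t\ge c>0$, so no atom survives.

We do not claim that the exponent $1/9$ is sharp. We do not know whether Theorem 1.2 holds without the sign condition, or whether exceptional times really occur in (1.10). For a fixed time and the data of [21], the rate obtained there is better than (1.7).

### 1.3 Outline of the proof

We construct no approximate solution, and we do not linearize about the Gaussian.

**Two deficits.** A vortex is never more concentrated than the heat kernel. Its energy and its enstrophy therefore fall short of the Gaussian values by nonnegative amounts $D$ and $Q$. The deficit $D$ controls both the distance to a Gaussian and the mass outside the core. It can grow only through the work done by the ambient flow.

**The work of the ambient flow.** As long as $I_i\lesssim\nu t$, this work equals a time derivative plus an error $O(L\sqrt{\nu t})$. The error is not proportional to $D$, so there is no exponential growth.

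**Averaging over pairs of particles.** It remains to propagate the bound on $I_i$. A particle at distance $r$ from the vortex turns at the rate $r^{-2}$. The background particles turn equally fast, so the ambient field cannot be treated as slow. We instead perform one step of classical averaging for each pair of particles, dividing their interaction by the difference of their angular velocities. This fails only when the two radii nearly coincide. Since the background is bounded, those pairs contribute little. The stretching rate drops from order one to $O(L^3\nu^{1/9})$.

**The diffusive time.** A background of the same sign can absorb only a bounded amount of energy. Hence $D+\int Q\,dt/t$ stays bounded, which gives Theorem 1.2.

**Organization of the paper.** Section 2 studies the deficits, and Section 3 sets up the bootstrap. Sections 4 and 5 estimate the energy deficit and a weighted moment. Section 6 concludes the proofs.

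**Notation.** We write $A\lesssim B$ for $A\le CB$, with $C$ depending only on the quantities listed in the theorem being proved. The viscosity is always small in terms of these quantities. We set $G_a=\Gamma_{1,a}$ and $G=G_0$. We fix a smooth nonincreasing function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

## 2. Comparison with the Gaussian profile

### 2.1 The fundamental solution

Let $p(x,t;y,s)$ be the fundamental solution of (1.4). It is positive, has unit integral in $x$ and in $y$, extends to $s=0$, and satisfies Gaussian upper bounds for each fixed $\nu$; see [10] and [11, Section 2]. Thus $\rho_i(t)=p(\cdot,t;z_i,0)$, and the $L^1$ and $L^\infty$ norms of $w$ do not increase. These bounds and the smoothness for $t>0$ justify the integrations by parts below.

For nonnegative integrable functions, write $h_1\preceq h_2$ if $\int_{B_r}h_1^*\le\int_{B_r}h_2^*$ for all $r$, where $*$ denotes the symmetric decreasing rearrangement. This implies $\int\Phi(h_1)\le\int\Phi(h_2)$ for every convex $\Phi\ge0$ with $\Phi(0)=0$.

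By [11, Sections 4 and 5], a solution of (1.4) with a smooth bounded divergence-free drift is dominated in this sense by the heat flow of its rearranged initial datum. It follows, as in that paper, that

$$
p(\cdot,t;y,s)\preceq\Gamma_{\nu(t-s),0}. \tag{2.1}
$$

Since $\|K\star g\|_\infty^2\lesssim\|g\|_1\|g\|_\infty$, we obtain, for $\nu t\le1$,

$$
p\le\frac1{4\pi\nu(t-s)},\qquad \|K\star\rho_i(t)\|_\infty+\|u(t)\|_\infty\lesssim(\nu t)^{-1/2}. \tag{2.2}
$$

Choose $C_*$ so that $\int_s^t\|u\|_\infty\le\frac14C_*\sqrt{(t-s)/\nu}$ for $0\le s<t\le1/\nu$. This quantity also bounds $|Z_i(t)-Z_i(s)|$. We have

$$
p\lesssim\frac1{\nu(t-s)}\exp\Big(-\frac{|x-y|^2}{32\nu(t-s)}\Big)\qquad\text{if }|x-y|\ge C_*\sqrt{(t-s)/\nu}. \tag{2.3}
$$

To see this, write $p$ as the composition of the kernels on the two halves of $[s,t]$. The intermediate point is at distance at least $|x-y|/2$ from one of $x$ and $y$. The kernel attached to that point is the law of a Brownian motion with drift $\pm u$, and the drift moves it by at most $|x-y|/4$. Bounding the other kernel by (2.2) gives (2.3).

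### 2.2 The energy and enstrophy deficits

Set

$$
E[h_1,h_2]=-\frac1{4\pi}\iint\log|x-y|\,h_1(x)h_2(y)\,dx\,dy,\qquad E[h]=E[h,h].
$$

We call $h$ *admissible* if it is a probability density with finite second moment and $h\preceq G$. For such $h$, define

$$
D(h)=E[G]-E[h],\qquad Q(h)=\|G\|_2^2-\|h\|_2^2\ge0.
$$

The function $m_a(r)=\int_{B_r(a)}(G_a-h)$ is nonnegative, and

$$
\int\phi(|\xi-a|)(h-G_a)\,d\xi=\int_0^\infty\phi'(r)\,m_a(r)\,dr. \tag{2.4}
$$

**Lemma 2.1.** *If $h$ is admissible, then $D(h)\ge0$ and*

$$
D(h)+Q(h)\lesssim\int|\xi|^2h\,d\xi-4, \tag{2.5}
$$

$$
\iint_{|\xi-\xi'|>2\lambda}h(\xi)h(\xi')\,d\xi\,d\xi'\le e^{-\lambda^2/8}+CD(h)\qquad(\lambda>0). \tag{2.6}
$$

*Proof.* Let $P_h(\lambda)=\iint_{|\xi-\xi'|>\lambda}hh$, so that $P_G(\lambda)=e^{-\lambda^2/8}$. The Riesz rearrangement inequality replaces $h$ by $h^*$ in $1-P_h$. Applying $h\preceq G$ to each factor then gives $P_h\ge P_G$. Since

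$$
4\pi D(h)=\int_0^\infty(P_h-P_G)\,\frac{d\lambda}\lambda,
$$

we get $D\ge0$. Restricting the integral to $[\lambda,2\lambda]$ gives (2.6).

Let $\psi_G=\frac1{2\pi}\log|\cdot|\star G$. The inequalities $E[h-G]\ge0$ and $\|h-G\|_2^2\ge0$ give

$$
D+Q\le\int(\psi_G-2G)(h-G).
$$

The radial derivative of $\psi_G-2G$ is at most $Cr$. Hence (2.5) follows from (2.4), used for this function and for $r^2$. ∎

We next use the stability of the logarithmic Sobolev inequality [4, Corollary 1.2]. After removing the Gaussian weight and rescaling, it states that there is $c_0>0$ such that, for $h\in H^1(\mathbb R^2)$,

$$
\|\nabla h\|_2^2-\frac12\int h^2\log\frac{2\pi h^2}{\|h\|_2^2}-\|h\|_2^2\ \ge\ c_0\inf_{a,c}\|h-cG_a\|_2^2. \tag{2.7}
$$

The left-hand side vanishes for $h=G$.

**Lemma 2.2.** *Let $\rho$ be a smooth solution of (1.4), with any bounded divergence-free drift, such that $h(\xi,t)=\nu t\,\rho(\sqrt{\nu t}\,\xi,t)$ is admissible. Then $Q(t)=Q(h(t))$ satisfies*

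$$
\inf_a\|h(t)-G_a\|_2^2\le C_1t\dot Q+C_2Q, \tag{2.8}
$$

*with absolute constants $C_1,C_2>0$.*

*Proof.* Put $n=\|h\|_2^2$ and $n_G=\|G\|_2^2$. The $L^2$ identity for (1.4) gives $\|\nabla h\|_2^2=\frac12(n+t\dot Q)$. The left-hand side of (2.7) therefore equals

$$
\tfrac12t\dot Q-\int h^2\log h+\varphi(n),\qquad\varphi(n)=\frac n2\log\frac n{2\pi}-\frac n2.
$$

The function $-z^2\log z$ is convex and nonnegative on $[0,1/4\pi]$. Hence

$$
-\int h^2\log h\le-\int G^2\log G=-\varphi(n_G).
$$

Since $\varphi$ is convex and $\varphi(0)=0$, we also have $\varphi(n)-\varphi(n_G)\le CQ$. Thus $c_0\inf_{a,c}\|h-cG_a\|_2^2\le\frac12t\dot Q+CQ$.

We may take $c\ge0$ in the infimum. Then

$$
\|h-G_a\|_2\le2\|h-cG_a\|_2+\|G\|_2-\|h\|_2\le2\|h-cG_a\|_2+\sqrt Q,
$$

and (2.8) follows. ∎

**Lemma 2.3.** *If $h$ is admissible, then $\inf_a\|h-G_a\|_2^2\lesssim D(h)$.*

*Proof.* For $t\ge1$ let $\rho(t)=e^{(t-1)\Delta}h$, so that $\rho(t)\preceq\Gamma_{t,0}$. The deficits of the rescaled profile satisfy $\dot D=-Q/t$ and $D\ge0$. Hence $\int_1^2Q\,dt\le2D(h)$.

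Integrate (2.8), with $\nu=1$, against a nonnegative bump function on $(1,2)$, and integrate by parts. We find $t\in(1,2)$ and a point $a$ such that

$$
2\int\Gamma_{t,a}\big(\Gamma_{t,a}-\rho(t)\big)=\|\rho(t)-\Gamma_{t,a}\|_2^2+Q(t)/t\lesssim D(h).
$$

By the semigroup property and (2.4), the left-hand side equals

$$
2\int\Gamma_{2t-1,a}(G_a-h)=2\int_0^\infty|\partial_r\Gamma_{2t-1,0}|\,m_a\,dr.
$$

Since $Q(h)\ge0$, we also have

$$
\|h-G_a\|_2^2\le2\int G_a(G_a-h)=2\int_0^\infty|\partial_rG|\,m_a\,dr.
$$

It remains to note that $|\partial_rG|\le9|\partial_r\Gamma_{2t-1,0}|$. ∎

From now on, $D_i(t)$ and $Q_i(t)$ denote the deficits of

$$
h_i(\xi,t)=\nu t\,\rho_i(Z_i+\sqrt{\nu t}\,\xi,t),
$$

which is admissible by (2.1). Let $\psi_i=\frac1{2\pi}\log|\cdot|\star\rho_i$ and $W_i=\int\rho_i\,u\cdot\nabla\psi_i$. Equation (1.4) gives

$$
\frac d{dt}E[\rho_i]=-W_i-\nu\|\rho_i\|_2^2,\qquad\dot D_i+\frac{Q_i}t=W_i. \tag{2.9}
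$$

## 3. Vortex variables and the ambient drift

### 3.1 The weight and the initial layer

Put $\eta=\nu^{1/9}$ and $R=\eta^{3/2}$, and define

$$
F(r)=2\big(1+(r/R)^{100}\big)\zeta(r/\eta),\qquad f(r)=\int_0^rsF(s)\,ds. \tag{3.1}
$$

We regard $f$ as a radial function of $y\in\mathbb R^2$, so that $\nabla f=Fy$. It is nondecreasing in $r$, and

$$
f=r^2\big(1+\tfrac1{51}(r/R)^{100}\big)\quad(r\le\eta),\qquad f\simeq\eta^{-48}\quad(r\ge\eta). \tag{3.2}
$$

Checking the ranges $r\le R$, $R\le r\le2\eta$ and $r\ge2\eta$ separately, we find

$$
\begin{gathered}
r^{2+j}|F^{(j)}|\lesssim f\quad(j=0,1,2),\\
|F-2|+r|F'|\lesssim R^{-4}r^2f,\qquad\Delta f\le4+CR^{-2}f.
\end{gathered}\tag{3.3}
$$

The quantity that we propagate is

$$
M_i(t)=\int f(|x-Z_i|)\,\rho_i\,dx.
$$

We also use the pointwise bound

$$
\rho_j(x,t)\le\nu t\qquad\text{for }|x-Z_j(t)|\ge d/8\text{ and all }j. \tag{3.4}
$$

Suppose that (3.4) holds and that the centers are at mutual distance at least $d$. Then the ambient vorticity $\mu_i=\omega-\gamma_i\rho_i$ is bounded in $L^1(\mathbb R^2)$ and in $L^\infty(B_{7d/8}(Z_i))$. The usual Biot–Savart estimates give, for $r=|x-Z_i|\le d/2$,

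$$
|K\star\mu_i(x)|\lesssim1,\qquad|K\star\mu_i(x)-K\star\mu_i(Z_i)|\lesssim r\log(e/r). \tag{3.5}
$$

**Lemma 3.1.** *Let $t_0=\nu^2$. Then $T_\nu^d\ge t_0$. For $0<t\le t_0$, the bound (3.4) holds and*

$$
M_i\le(4+C\nu^{1/2})\,\nu t,\qquad D_i+Q_i\lesssim\sqrt{t/\nu}. \tag{3.6}
$$

*Proof.* We have $|Z_i-z_i|\le C_*\nu^{1/2}$, so the centers stay apart. By (2.3),

$$
\rho_i\lesssim(\nu t)^{-1}e^{-r^2/(128\nu t)}\qquad\text{for }r=|x-Z_i|\ge2C_*\nu^{1/2}.
$$

This proves (3.4). Together with (3.5) and (2.2), it also gives $\int|K\star\mu_i|^2\rho_i\lesssim1$.

The self-induced velocity does not change $I_i$, so $\dot I_i\le4\nu+C\sqrt{I_i}$, with $I_i(0^+)=0$. This yields first $I_i\lesssim\nu t$, and then $I_i\le4\nu t(1+C\sqrt{t/\nu})$. The bound on the deficits follows from (2.5).

Finally, $f\le(1+\nu)r^2$ for $r\le2C_*\nu^{1/2}$. The remaining region contributes at most $C\eta^{-48}e^{-c/t}\le\nu^2t$ to $M_i$. ∎

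We may therefore define

$$
\mathcal D_i(t)=D_i(t)+\int_0^tQ_i(s)\,\frac{ds}s.
$$

It satisfies $\dot{\mathcal D}_i=W_i$ and $\mathcal D_i(0^+)=0$, and $\mathcal D_i\lesssim\nu^{1/2}$ on $(0,t_0]$.

### 3.2 The bootstrap interval

Let $t_*\in[t_0,T_\nu^d]$ be the largest time such that $M_i(t)\le5\nu t$ on $(0,t_*]$ for all $i$. Note that $t_*\le1/\eta$.

**Lemma 3.2.** *For $0<t\le t_*$, the bound (3.4) holds and*

$$
I_i\le M_i+\nu^2t\le6\nu t. \tag{3.7}
$$

*Proof.* By (3.2), the mass of $\rho_i(t)$ outside $B_\eta(Z_i)$ is at most $C\eta^{48}\nu t\le\nu^6t$. The region $\eta\le r\le1/\nu$ thus contributes at most $\nu^4t$ to $I_i$. The region $r\ge1/\nu$ contributes at most $C\nu^3t$, by (2.3). This proves (3.7).

For $t>t_0$, set $s=t-\nu^2$ and write $\rho_j(x,t)=\int p(x,t;y,s)\rho_j(y,s)\,dy$. Let $|x-Z_j(t)|\ge d/8$. By (2.2), the points $y$ outside $B_\eta(Z_j(s))$ contribute at most $\nu^{-3}\nu^6t$. The other points satisfy $|x-y|\ge d/16$, so by (2.3) they contribute at most $C\nu^{-3}e^{-c/\nu^3}$. This proves (3.4). ∎

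### 3.3 The moving frame

Until the end of Section 5 we fix $i$, drop it from the notation, and take $t\le t_*$. We use the variable $y=x-Z(t)$, with polar coordinates $(r,\theta)$. Then $\rho$ and $\mu$ solve (1.4) with the drift

$$
U=\gamma v+V,\qquad v=K\star\rho=\nabla^\perp\psi,\qquad V=K\star\mu-\dot Z,
$$

and $\int y\rho=0$.

Since $\int v\rho=0$, we have $\dot Z=\int(K\star\mu)\rho$. We use (3.5) for $r\le d/2$, and (2.2) and (3.7) for $r\ge d/2$. This gives

$$
|\dot Z-(K\star\mu)(0)|\lesssim\sqrt{\nu t}\,|\log\nu t|. \tag{3.8}
$$

Consequently $|\dot Z|\lesssim1$, and for $t\ge t_0$,

$$
|V|\lesssim L(r+\sqrt{\nu t})\quad(r\le d/2),\qquad\|U\|_\infty+\|V\|_\infty\lesssim(\nu t)^{-1/2}. \tag{3.9}
$$

Identify $\mathbb R^2$ with $\mathbb C$, so that $\overline{K(y)}=1/(2\pi\mathrm iy)$. The identity $\frac1{y-x}=\frac1y+\frac x{y^2}+\frac{x^2}{y^2(y-x)}$ and $\int x\rho=0$ give

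$$
\overline{(v-K)(y)}=\frac1{2\pi\mathrm i\,y^2}\int\frac{x^2\rho(x)}{y-x}\,dx. \tag{3.10}
$$

Let $\Theta(y)=\int|x|^2\rho(x)\,|y-x|^{-1}dx$. Then

$$
|v-K|\le r^{-2}\Theta,\qquad|v-K|\lesssim\nu t\quad(r\ge d/4). \tag{3.11}
$$

For the second bound, split $\Theta$ at $|y-x|=d/8$ and use (3.4) and (3.7).

For $0<\alpha\le1$, the annulus $\{|r-s|\le\alpha s\}$ has area $O(\alpha s^2)$. It meets any disc of radius $\varrho$ in an area $O(\varrho\min\{\varrho,\alpha s\})$. Therefore

$$
\begin{aligned}
\sup_x\int_{|r-s|\le\alpha s}\frac{dy}{|y-x|}&\lesssim s\alpha\log\frac e\alpha,\\
\int_{|r-s|\le\alpha s}\Theta\,dy&\lesssim Is\alpha\log\frac e\alpha.
\end{aligned}\tag{3.12}
$$

## 4. Estimate for the energy deficit

**Proposition 4.1.** *For $0<t\le t_*$,*

$$
\mathcal D(t)\lesssim\Lambda(t):=L\nu^{1/2}(1+t)^{3/2}\lesssim L\eta^3. \tag{4.1}
$$

*Proof.* By Lemma 3.1, it suffices to consider a time $t_1\in[t_0,t_*]$. Put $\varepsilon=\sqrt{\nu t_1}$ and $\ell=\sqrt\varepsilon$. We work on $[t_0,t_1]$, where $I\le6\varepsilon^2$.

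Let $\varphi$ be a smooth radial probability density supported in $\{\ell/2\le r\le\ell\}$, and let $\bar\psi=\frac1{2\pi}\log|\cdot|\star\varphi$. Then $|\nabla\bar\psi|\le1/r$, $\nabla\bar\psi=0$ for $r\le\ell/2$, and $\nabla^\perp\bar\psi=K$ for $r\ge\ell$.

Set $\phi=\psi-\bar\psi$, and write $V=\nabla^\perp\Psi$ with $\Psi(0)=0$. Since $\rho-\varphi$ has zero mass and zero first moments, $\phi=O(r^{-2})$ at infinity. Green's formula gives

$$
P:=\int\phi\,\mu=\int(\rho-\varphi)\Psi,\qquad\int(\partial_t\phi)\,\mu=\int\Psi\,\partial_t\rho.
$$

Since $\int\rho\nabla\psi=0$, we have $W=\int\rho\,V\cdot\nabla\psi$. Moreover, $U\cdot\nabla\Psi=-\gamma V\cdot\nabla\psi$. Differentiating $P$ with the equations for $\rho$ and $\mu$ therefore yields

$$
\gamma W=-\dot P+\int\mu\,U\cdot\nabla\phi+\nu\int(2\rho-\varphi)\mu. \tag{4.2}
$$

The last term is $O(\nu)$, because $\mu$ is bounded for $r\le d/2$ and $\rho\le1$ for $r\ge d/2$.

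By (3.9), $|\Psi|\lesssim L(r^2+\varepsilon^2)$ for $r\le d/2$, and $|\Psi|\lesssim(\nu t)^{-1/2}r$ everywhere. Hence

$$
|P|\lesssim L\ell^2+(\nu t)^{-1/2}I(t)\lesssim L\varepsilon.
$$

We turn to the middle term of (4.2). By (3.9) and (3.11), the region $r\ge d/2$ contributes $O(\sqrt{\nu t})$. In the region $r\le d/2$, we use that $\mu$ is bounded and that

$$
U\cdot\nabla\phi=-\gamma(v-K)\cdot\nabla\bar\psi+V\cdot\nabla\phi.
$$

Summing (3.12) over dyadic annuli, with $\alpha=1$, we obtain

$$
\int|v-K||\nabla\bar\psi|\le\int_{r\ge\ell/2}r^{-3}\Theta\lesssim\frac{\varepsilon^2}{\ell^2}=\varepsilon,
$$

$$
\int_{r\le d/2}|V||\nabla\phi|\lesssim L\ell\int_{r\le\ell}|\nabla\phi|+L\int_{\ell\le r\le d/2}r^{-1}\Theta\lesssim L\ell^2+L^2\varepsilon^2\lesssim L\varepsilon.
$$

Integrating (4.2) gives $\mathcal D(t_1)\lesssim\nu^{1/2}+L(1+t_1)\varepsilon\lesssim\Lambda(t_1)$. The last inequality in (4.1) follows from $t_*\le1/\eta$. ∎

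**Corollary 4.2.** *For $0<t\le t_*$,*

$$
\int_{r\ge L\sqrt{\nu t}}\rho\lesssim\Lambda(t),\qquad\|\rho(t)-\Gamma_{\nu t,0}\|_1\lesssim L\sqrt{\Lambda(t)}. \tag{4.3}
$$

*Proof.* The rescaled profile $h$ has zero first moments and second moment at most $6$. Thus $\int_{B_4}h\ge5/8$. With $\lambda=3\sqrt L$, the bounds (2.6) and (4.1) give $\int_{|\xi|>2\lambda+4}h\lesssim\Lambda$. This implies the first estimate.

Lemma 2.3 provides a point $a$ with $\|h-G_a\|_2\lesssim\sqrt\Lambda$. Hence

$$
\|h-G_a\|_1=2\int(G_a-h)_+\lesssim\lambda\sqrt\Lambda+e^{-\lambda^2/4}\lesssim\lambda\sqrt\Lambda.
$$

This is small, so $|a|\le4$. Splitting at $|\xi|=3\lambda$ and using the Cauchy–Schwarz inequality in the outer part, we get

$$
|a|=\Big|\int\xi\,(G_a-h)\Big|\lesssim\lambda^2\sqrt\Lambda.
$$

Since $\|G_a-G\|_1\lesssim|a|$, the second estimate follows. ∎

## 5. Estimate for the weighted moment

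**Proposition 5.1.** *For $t_0\le t_1\le t_*$, one has $M(t_1)\le(4+C/L)\,\nu t_1$.*

Throughout this section we fix $t_1$ and work on $[t_0,t_1]$. We put

$$
\varepsilon=\sqrt{\nu t_1}\le\eta^4,\qquad r_0=\varepsilon/\eta\in[\nu^{3/2},\eta^3],\qquad\zeta_0=\zeta(r/r_0).
$$

Let $m(s)=\int_{r\ge s}\rho$. By (3.7) and (4.3),

$$
M+I\lesssim\varepsilon^2,\qquad m(L\varepsilon)\lesssim L\eta^3,\qquad\|\rho-\Gamma_{\nu t,0}\|_1\lesssim L^{3/2}\eta^{3/2}. \tag{5.1}
$$

### 5.1 The self-interaction

**Lemma 5.2.** *Let $\Phi$ be smooth, with polynomial growth and $\nabla\Phi=O(r^4)$ at the origin. Set*

$$
\Phi^\sharp(r)=\sup_{r/2\le|z|\le r}\big(|\nabla^2\Phi(z)|+|\nabla\Phi(z)|/|z|\big).
$$

*Then*

$$
\Big|\int\rho\,(v-K)\cdot\nabla\Phi\Big|\lesssim I\int r^{-3}|\nabla\Phi|\,\rho+\int\Phi^\sharp(r)\,m(r/2)\,\rho. \tag{5.2}
$$

*Proof.* Regard $\nabla\Phi$ as a complex number and put $B=\nabla\Phi/y^4$. By (3.10) and symmetrization, the integral equals

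$$
\frac1{4\pi}\operatorname{Im}\iint x^2y^2\,\frac{B(y)-B(x)}{y-x}\,\rho(x)\rho(y)\,dx\,dy.
$$

If $|x-y|\ge\frac12\max(|x|,|y|)$, the kernel is at most

$$
2|x|^2|y|^{-3}|\nabla\Phi(y)|+2|y|^2|x|^{-3}|\nabla\Phi(x)|.
$$

These pairs give the first term of (5.2). For the other pairs we may assume $|x|\le|y|$. The segment from $x$ to $y$ then lies in $\{|y|/2\le|z|\le|y|\}$, and the mean value theorem bounds the kernel by $C\Phi^\sharp(|y|)$. These pairs give the second term. ∎

### 5.2 The corrector

The next lemma removes the stretching by the ambient flow outside the core.

**Lemma 5.3.** *There is a smooth function $\chi(y,t)$, supported in $\{r_0\le r\le2\eta\}$, such that*

$$
|\nabla^j\chi|\lesssim L^2\eta^{-j}r^{2-j}f\qquad(j=0,1,2), \tag{5.3}
$$

$$
\big|\partial_t\chi+\gamma K\cdot\nabla\chi+(1-\zeta_0)V\cdot\nabla f\big|\lesssim L^3\eta f. \tag{5.4}
$$

*Proof. Step 1: definition.* For $q\in\mathbb C$, let $g(q)=\log|1-q|+\operatorname{Re}q$. The Biot–Savart law and the identity $y\cdot\nabla^\perp=-\partial_\theta$ give

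$$
y\cdot\big(V(y)-V(0)\big)=-\frac1{2\pi}\int\partial_\theta\big[g(y/y')\big]\,\mu(y')\,dy'. \tag{5.5}
$$

Define

$$
\beta(\varrho)=\big(1-\zeta(|\varrho-1|/\eta)\big)\,\zeta(\eta\varrho),\qquad\kappa(q)=\frac{\beta(|q|)\,g(q)}{\gamma\,(1-|q|^2)}.
$$

The cutoff removes the resonant circle $|q|=1$, so $\kappa$ is smooth and compactly supported. Set

$$
k(y,y')=\kappa(y/y'),\qquad A(r)=r^2F(r)(1-\zeta_0),\qquad\chi(y,t)=A(r)\int k(y,y')\,\mu(y',t)\,dy'.
$$

By (3.3), $r^j|A^{(j)}|\lesssim f$ for $j\le2$. Both sides of the left-hand expressions in (5.3) and (5.4) vanish outside $\{r_0\le r\le2\eta\}$, so we assume that $r$ lies in this range. We write $s=|y'|$.

*Step 2: bounds on the kernel.* For $j\le2$, the derivatives $|\nabla^jg|$ are $O(|q|^{2-j})$ near $0$ and $O(|q|^{1-j})$ near infinity. Near $q=1$ they are $O(|1-q|^{-j})$, with a logarithm when $j=0$. Consequently,

$$
r^j|\nabla_y^jk|+s^j|\nabla_{y'}^jk|\lesssim b_j:=
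\begin{cases}
(s/r)\,\mathbf 1_{\{s\ge\eta r/2\}},&s\le r/2,\\[1mm]
L\,|s/r-1|^{-1-j}\,\mathbf 1_{\{|s/r-1|\ge\eta/2\}},&r/2<s<2r,\\[1mm]
(r/s)^2,&s\ge2r.
\end{cases}
$$

Direct integration gives

$$
\int_{s\le d/2}b_j\,dy'\lesssim L^2r^2\eta^{-j},\qquad\int s^{-2}b_2\,dy'\lesssim L\eta^{-2}. \tag{5.6}
$$

Since $\mu$ is bounded for $s\le d/2$ and is integrable, (5.3) follows.

We also have

$$
\int s^{-3}b_1\,\Theta(y')\,dy'\lesssim\frac{L^2\varepsilon^2}{\eta r^2}\le L^2\eta. \tag{5.7}
$$

Indeed, by (3.12), the set where $|s/r-1|\simeq\alpha$ contributes $O(L^2I/(\alpha r^2))$, for each dyadic $\alpha\in[\eta/2,1]$. A dyadic annulus of radius $s\in[\eta r/2,r/2]$ contributes $O(I/(rs))$, and one of radius $s\ge2r$ contributes $O(Ir^2/s^4)$. All three sums are geometric.

*Step 3: the time derivative.* The equation for $\mu$ gives

$$
\partial_t\chi=A\int\gamma K(y')\cdot\nabla_{y'}k\;\mu\,dy'+A\,\mathcal R[k],
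$$

where

$$
\mathcal R[k]=\int\big((U-\gamma K)\cdot\nabla_{y'}k+\nu\Delta_{y'}k\big)\,\mu\,dy'.
$$

We claim that $|\mathcal R[k]|\lesssim L^3\eta$. Write $k=k_1+k_2$ with $k_1=k\,\zeta(4s/d)$.

The function $k_1$ obeys the bounds of Step 2. On its support, $\mu$ is bounded and $\varepsilon/2\le s\le d/2$. There, by (3.9) and (3.11), $|U-\gamma K|\lesssim Ls+s^{-2}\Theta$. Hence (5.6) and (5.7) give

$$
|\mathcal R[k_1]|\lesssim L^3r^2/\eta+L^2\eta+\nu L\eta^{-2}\lesssim L^3\eta.
$$

The function $k_2$ is supported in $\{s\ge d/4\}$, and its first and second derivatives in $y'$ are $O(r^2)$. On this set, $U-\gamma K$ is the sum of $K\star\mu$ and the bounded field $\gamma(v-K)-\dot Z$. By symmetrization,

$$
\Big|\int\mu\,(K\star\mu)\cdot\nabla_{y'}k_2\Big|\lesssim\|\nabla_{y'}^2k_2\|_\infty\|\mu\|_1^2.
$$

Thus $|\mathcal R[k_2]|\lesssim r^2\lesssim\eta^2$, and the claim follows.

*Step 4: the cancellation.* We have $\gamma K\cdot\nabla=\Omega(r)\partial_\theta$ with $\Omega(r)=\gamma/(2\pi r^2)$. The kernel $k$ depends on the angles only through $\theta-\theta'$. Moreover, with $q=y/y'$,

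$$
\Omega(r)-\Omega(s)=\frac\gamma{2\pi r^2}\,(1-|q|^2).
$$

Step 3 therefore yields

$$
\partial_t\chi+\gamma K\cdot\nabla\chi=\frac{F(1-\zeta_0)}{2\pi}\int\beta(r/s)\,\partial_\theta\big[g(y/y')\big]\,\mu\,dy'+O(L^3\eta f).
$$

We add $(1-\zeta_0)V\cdot\nabla f$ and use (5.5). Two terms remain besides the error above. The first is

$$
(1-\zeta_0)\,|V(0)\cdot\nabla f|\lesssim L\varepsilon f/r_0=L\eta f.
$$

The second is the displayed integral term with $\beta$ replaced by $\beta-1$. This factor is supported where $|s-r|\le3\eta r$ or $s\le\eta r$, and $\mu$ is bounded there. Also,

$$
\big|\partial_\theta[g(y/y')]\big|\le\frac r{|y-y'|}+\frac rs.
$$

By (3.12), the second term is $O(L\eta r^2F)=O(L\eta f)$. This proves (5.4). ∎

### 5.3 Proof of Proposition 5.1

The equation for $\rho$ gives

$$
\begin{aligned}
\frac d{dt}\int(f+\chi)\rho={}&\int\big(\partial_t\chi+\gamma K\cdot\nabla\chi+(1-\zeta_0)V\cdot\nabla f\big)\rho\\
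&+\int\big(V\cdot\nabla\chi+\nu\Delta\chi+\nu\Delta f\big)\rho\\
&+\gamma\int\big(v\cdot\nabla f+(v-K)\cdot\nabla\chi\big)\rho+\int\zeta_0\,V\cdot\nabla f\,\rho.
\end{aligned}
$$

The first integral is $O(L^3\eta M)$, by (5.4). The second is at most $4\nu+CL^3\eta M$, by (3.3), (3.9) and (5.3), since $r\le2\eta$ on the support of $\chi$.

For the third integral, note that $\int\rho\,v\cdot y=0$ and that $K$ is tangent to circles. Thus

$$
\int\rho\,v\cdot\nabla f=\int\rho\,(v-K)\cdot\nabla(f-r^2).
$$

Apply Lemma 5.2 to $f-r^2$, using (3.3) and $m(r/2)\le4I/r^2$. This bounds the last integral by $CIR^{-4}M\lesssim\eta^2M$. Applying the same lemma to $\chi$, with (5.1) and (5.3), we get

$$
\Big|\int\rho\,(v-K)\cdot\nabla\chi\Big|\lesssim L^2\Big(\frac I{\eta r_0^2}+\frac{m(r_0/2)}{\eta^2}\Big)M\lesssim L^3\eta M.
$$

In the fourth integral we may replace $\rho$ by $\rho-\Gamma_{\nu t,0}$. Indeed, $V$ is divergence free and $\zeta_0\Gamma_{\nu t,0}\nabla f$ is a compactly supported gradient. On the support of $\zeta_0$ we have $r\le2r_0\le R$, so $|V\cdot\nabla f|\lesssim L(r^2+\varepsilon^2)$. Splitting at $r=L\varepsilon$ and using (5.1), we bound this integral by a constant times

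$$
L^3\varepsilon^2\cdot L^{3/2}\eta^{3/2}+Lr_0^2\big(L\eta^3+e^{-L^2/4}\big)\lesssim L^2\eta\,\varepsilon^2.
$$

Altogether,

$$
\frac d{dt}\int(f+\chi)\rho\le4\nu+CL^3\eta\,\nu t_1.
$$

By (5.3), $|\chi|\lesssim L^2\eta^2f$. We integrate over $[t_0,t_1]$ and use (3.6) at time $t_0$. Since $L^3\eta\,t_1\le L^3\eta\,T_\nu=1/L$, we obtain $M(t_1)\le(4+C/L)\,\nu t_1$. ∎

## 6. Coupled bootstrap and proofs of the main results

### 6.1 The energy balance

In this subsection we assume that all $\gamma_i>0$, $w_0\ge0$ and $\int|x|^2w_0<\infty$. Then

$$
\int|x|^2\omega(t)=\int|x|^2\omega_0+4\nu t\int\omega_0,\qquad\frac d{dt}E[\omega]=-\nu\|\omega\|_2^2.
$$

Define

$$
\begin{aligned}
\mathcal H&=E[\omega]-\sum_i\gamma_i^2E[\rho_i]=\sum_{i\ne j}\gamma_i\gamma_jE[\rho_i,\rho_j]+2\sum_i\gamma_iE[\rho_i,w]+E[w],\\
X&=\|\omega\|_2^2-\sum_i\gamma_i^2\|\rho_i\|_2^2\ge0.
\end{aligned}
$$

As $t\to0$, the function $\mathcal H$ has a finite limit $\mathcal H_0$ that depends only on $\omega_0$. This follows from (2.3), the convergence $w(t)\to w_0$ in $L^1\cap L^2$, and the bound on the second moment. By (2.9), $\dot{\mathcal H}=\sum_i\gamma_i^2W_i-\nu X$. Hence

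$$
\sum_i\gamma_i^2\,\mathcal D_i(t)=\mathcal H(t)-\mathcal H_0+\nu\int_0^tX\,ds. \tag{6.1}
$$

### 6.2 Proof of Theorem 1.1

Proposition 5.1 gives $M_i(t_*)<5\nu t_*$ for every $i$. By continuity, $t_*=T_\nu^d$.

Estimate (1.6) now follows from (3.6), (3.7) and Proposition 5.1, and (1.7) follows from (4.3). The first line of (1.8) follows from (3.8) and from the second bound in (3.11), applied to the vortices $j\ne i$. For the second line, (3.11) and (3.12) give

$$
\|v-K\|_1\le\int_{r\le\sqrt{\nu t}}(|v|+|K|)+\int_{r\ge\sqrt{\nu t}}r^{-2}\Theta\lesssim\sqrt{\nu t}.
$$

It remains to prove the last assertion. For any admissible $d$ and all small $\nu$, (4.1) and (6.1) give $\mathcal H\le\mathcal H_0+1$ on $(0,T_\nu^d]$. Since $\log|x-y|\le|x|+|y|$, the second moment of $\omega$ bounds each term of $\mathcal H$ from below, independently of $d$. Hence $E[\rho_i,\rho_j]\le C_0$ for $i\ne j$, with $C_0$ independent of $d$. On the other hand, Jensen's inequality gives

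$$
E[\rho_i,\rho_j]\ge-\frac1{8\pi}\log\big(|Z_i-Z_j|^2+I_i+I_j\big).
$$

Therefore $|Z_i-Z_j|\ge\frac12e^{-4\pi C_0}$ on $(0,T^d_\nu]$ for small $\nu$. Choosing $d$ smaller than this number forces $T_\nu^d=T_\nu$. ∎

### 6.3 Proof of Theorem 1.2

For $g\ge0$, the sign of $w$ gives $E[g,w]\lesssim\|g\|_1\|w\|_\infty$. Thus $\mathcal H\le C$ for all times. Moreover, $X=2\gamma_1\int\rho_1w+\|w\|_2^2\le C$. Hence (6.1) yields

$$
D_1(t)+\int_0^tQ_1(s)\,\frac{ds}s\le C,\qquad0<t\le1/\nu. \tag{6.2}
$$

Since $h_1\le1/4\pi$, the negative part of the logarithm contributes a bounded amount to $E[h_1]$. Therefore (6.2) implies $\iint\log_+|\xi-\xi'|\,h_1h_1\le C$. There is then a point $\xi'$ with $\int\log_+|\xi-\xi'|\,h_1(\xi)\,d\xi\le C$, and Chebyshev's inequality gives (1.9).

Next, divide (2.8) by $t$ and integrate. Since $0\le Q_1\le\|G\|_2^2$, the bound (6.2) gives

$$
\int_0^{1/\nu}\inf_a\|h_1(t)-G_a\|_2^2\,\frac{dt}t\le C.
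$$

By Hölder's inequality,

$$
\|h_1-G_a\|_1=2\int(G_a-h_1)_+\le2\int G_a^{1/3}|h_1-G_a|^{2/3}\lesssim\|h_1-G_a\|_2^{2/3}.
$$

The rescaling preserves the $L^1$ norm, so (1.10) follows. ∎

### 6.4 Proof of Corollary 1.3

By (1.6) or (1.9), for each $t\ge0$ the density $\rho_1(t_n+t)$ has mass $1-o(1)$ in a disc of radius $o(1)$. Let $a_n$ be the center of this disc for $t=0$, and denote the translated solution by $(\rho_n,w_n)$.

If $\phi$ has bounded first and second derivatives, then

$$
\begin{aligned}
\frac d{dt}\int\phi\rho_n={}&\frac{\gamma_1}2\iint K(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big)\rho_n(x)\rho_n(y)\,dx\,dy\\
&+\int\big(\nabla\phi\cdot K\star w_n+\nu_n\Delta\phi\big)\rho_n.
\end{aligned}\tag{6.3}
$$

The right-hand side is $O(\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty)$. This gives equicontinuity in time. With $\phi=\zeta(|x|/\lambda)$ and $\lambda$ large, it also gives tightness on bounded time intervals. Along a subsequence, $\rho_n(t)\rightharpoonup\delta_{z(t)}$ for every $t$, with $z$ continuous. It follows that $K\star\rho_n(t)\to K(\cdot-z(t))$ in $L^1_{\rm loc}$.

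The velocities are bounded in $L^1_{\rm loc}$, so $w_n$ is equicontinuous in time with values in distributions. After a further extraction, $w_n(t)\rightharpoonup\bar w(t)$ weak-$*$ in $L^\infty$ for every $t$, and $K\star w_n(t)\to K\star\bar w(t)$ locally uniformly. We may therefore pass to the limit in (1.4) for $w_n$, which gives the first equation of (1.1).

Finally, fix $S>0$ and take $\phi$ in (6.3) equal to a coordinate function on a large disc containing $z([0,S])$. The double integral is bounded by a constant times the mass of $\rho_n$ outside that disc, which tends to zero. Hence $\dot z=(K\star\bar w)(z)$. ∎

## References

1. C. Bjorland, The vortex-wave equation with a single vortex as the limit of the Euler equation, *Comm. Math. Phys.* 305 (2011).
2. D. Cao and G. Wang, Global persistence of nearly radial concentrated vortices in a bounded domain, arXiv:2609.00645.
3. S. Ceci and C. Seis, On the dynamics of vortices in viscous 2D flows, arXiv:2203.07185.
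4. J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank and M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, *Camb. J. Math.* (2025), arXiv:2209.08651.
5. M. Dolce and M. Donati, Viscous vortex crystals, arXiv:2602.23134.
6. M. Dolce and Th. Gallay, The long way of a viscous vortex dipole, arXiv:2407.13562.
7. M. Dolce and A. Tirotta, Long-time dynamics of viscous Gröbli triangles, arXiv:2610.30038.
8. M. Donati, Construction of unstable concentrated solutions of the Euler and gSQG equations, *Discrete Contin. Dyn. Syst.* (2024).
9. M. Donati and Th. Gallay, Fast relaxation of a viscous vortex in an external flow (2026).
10. I. Gallagher and Th. Gallay, Uniqueness for the two-dimensional Navier–Stokes equation with a measure as initial vorticity, *Math. Ann.* 332 (2005).
11. I. Gallagher, Th. Gallay and P.-L. Lions, On the uniqueness of the solution of the two-dimensional Navier–Stokes equation with a Dirac mass as initial vorticity, *Math. Nachr.* 278 (2005), arXiv:math/0410344.
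12. Th. Gallay, Interaction of vortices in weakly viscous planar flows, *Arch. Ration. Mech. Anal.* 200 (2011).
13. D. Guo, I.-J. Jeong and L. Zhao, Global dynamics of a single vortex ring, arXiv:2602.20131.
14. D. Iftimie, T. C. Sideris and P. Gamblin, On the evolution of compactly supported planar vorticity, *Comm. Partial Differential Equations* 24 (1999).
15. C. Lacave and E. Miot, Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex, *SIAM J. Math. Anal.* 41 (2009).
16. C. Marchioro and M. Pulvirenti, On the vortex-wave system, in *Mechanics, Analysis and Geometry: 200 Years after Lagrange*, North-Holland, 1991.
17. C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows, *Comm. Math. Phys.* 154 (1993).
18. D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.
19. D. Meyer, A uniqueness theorem for the vortex-wave system with non-constant vorticity near the point vortex, arXiv:2608.29721.
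20. Toan T. Nguyen and Trinh T. Nguyen, The inviscid limit of Navier–Stokes equations for vortex-wave data on $\mathbb R^2$, *SIAM J. Math. Anal.* 51 (2019).
21. Trinh T. Nguyen, Global-in-time inviscid limit of the Navier–Stokes equations for vortex-wave data, arXiv:2609.32233.
22. D. A. Schecter and D. H. E. Dubin, Vortex motion driven by a background vorticity gradient, *Phys. Rev. Lett.* 83 (1999).
23. B. Turkington, On the evolution of a concentrated vortex in an ideal fluid, *Arch. Ration. Mech. Anal.* 97 (1987).
24. P. Zhang and Y. Zhang, Long time evolution of a pair of 2D viscous point vortices, arXiv:2510.03991.
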